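# Two-point product estimates: Lipschitz regularity for the two-phase (p,q)-Laplacian and the fractional Friedland–Hayman inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pointwise substitute for the Alt–Caffarelli–Friedman formula for a p-subharmonic and a q-subharmonic function with disjoint positivity sets. It holds in every dimension and for all p,q∈(1,∞). We deduce that local minimizers of ∫|∇u⁺|^p+|∇u⁻|^q are locally Lipschitz, which answers a question of Colombo, Kim and Shahgholian. We also obtain Lipschitz regularity for viscosity solutions with bounded right-hand sides and an essentially arbitrary transmission law. The same method proves the conjecture that the exponent in the fractional Alt–Caffarelli–Friedman formula equals s.

## 1. Introduction

Throughout, n≥2, 1<p,q<∞, and

$$a=\sqrt{p-1},\qquad b=\sqrt{q-1},\qquad \theta=\frac{a}{a+b}.$$

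### 1.1 Previous results

For the Laplacian, Lipschitz regularity in two-phase problems follows from the monotonicity formula of Alt, Caffarelli and Friedman [ACF] and its inhomogeneous version [CJK]. Both rest on the Friedland–Hayman inequality [FH]. We treat three settings where such a tool has been missing.

**The (p,q) transmission problem.** Colombo, Kim and Shahgholian [CKS] studied local minimizers of

$$J(u)=\int |\nabla u^+|^p+|\nabla u^-|^q .$$

They proved Hölder continuity with some exponent, and regularity of flat free boundaries. They left Lipschitz regularity open, calling it "a very challenging issue".

**Viscosity solutions.** For p=q, Dipierro and Karakhanyan [DK2] proved that minimizers of the p-Bernoulli functional are Lipschitz. For viscosity solutions with the free boundary condition $u_\nu^+=G(u_\nu^-,x)$, the best result I know is that of Ferrari and Lederman [FL], which builds on De Silva and Savin [DS]. It requires p=q, $G_t\to1$ and $G_{tt}=O(1/t)$ as t→∞, and Hölder dependence on x. If p≠2 and the right-hand side is nonzero, it also requires that G be independent of x and that G(t)/t be eventually strictly decreasing.

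**The fractional formula.** Terracini, Verzini and Zilio [TVZ1, TVZ2] proved a monotonicity formula for $(-\Delta)^s$ with an implicit exponent $\nu_s^{ACF}\in(0,s]$. The conjecture $\nu_s^{ACF}=s$ is recorded by Terracini, Tortone and Vita [TTV, §1.1]. The best bounds I know are from that paper: $\nu_s^{ACF}\ge s/2$ in general, $\nu_s^{ACF}\ge s-1/4$ if n=2, and $\nu_s^{ACF}\to1$ as s→1.

### 1.2 New results

**Theorem A (product estimate).** Let $u,v\in C(\overline B_1)$ be nonnegative with uv=0. Suppose $\Delta_pu\ge0$ in $B_1\cap\{u>0\}$ and $\Delta_qv\ge0$ in $B_1\cap\{v>0\}$. Then

$$u(x)^\theta v(y)^{1-\theta}\le C(n,p,q)\,\|u\|_\infty^\theta\|v\|_\infty^{1-\theta}\,|x-y|\qquad (x,y\in B_{1/2}).$$

In particular, if u and v are nonzero and homogeneous of degrees α and β, then

$$\sqrt{p-1}\,(\alpha-1)+\sqrt{q-1}\,(\beta-1)\ge0. \tag{1.1}$$

For p=q, (1.1) is the Friedland–Hayman inequality α+β≥2 for the p-Laplacian.

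No other weight can replace θ. Indeed, by Dobrowolski's formula (see [DK1, §7]), the positive homogeneous p-harmonic function vanishing on the sides of a planar sector of opening π(1−τ) has degree 1+τ/a+O(τ²). Complementary sectors, with τ of either sign, force θ/a=(1−θ)/b.

**Theorem B (minimizers).** Every local minimizer u of J in an open set Ω is locally Lipschitz. If $\overline B_r\subset\Omega$, then

$$\operatorname*{ess\,sup}_{B_{r/4}}\big(|\nabla u^+|^p+|\nabla u^-|^q\big)\le C(n,p,q)\Big[\big(r^{-1}\sup_{B_r}u^+\big)^p+\big(r^{-1}\sup_{B_r}u^-\big)^q\Big].$$

This is optimal for p≠q. Slicing in the $x_n$ direction shows that $\alpha x_n^+-\beta x_n^-$ is a minimizer whenever $(p-1)\alpha^p=(q-1)\beta^q$.

For $u\in C(B_1)$ put $\Omega_+=\{u>0\}$, $\Omega_-=\{u\le0\}^\circ$ and $\Gamma=B_1\cap\partial\Omega_+$. As in [FL], we say that $G_0(u_\nu^-)\le u_\nu^+\le G_1(u_\nu^-)$ on Γ *in the viscosity sense* if the following holds. Whenever z∈Γ, α,β>0, and φ is C² near z with φ(z)=0 and |∇φ(z)|=1,

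$$\begin{aligned}\alpha\varphi^+-\beta\varphi^-\le u\ \text{ near }z&\implies \alpha\le G_1(\beta),\\ \alpha\varphi^+-\beta\varphi^-\ge u\ \text{ near }z&\implies \alpha\ge G_0(\beta).\end{aligned}\tag{1.2}$$

**Theorem C (viscosity solutions).** Let $G_0,G_1:(0,\infty)\to[0,\infty)$ be any functions with $G_0(t)\to\infty$ as t→∞. Let $u\in C(B_1)$ be bounded, satisfy (1.2), and be a weak solution of

$$\Delta_pu=f_+\ \text{ in }\Omega_+,\qquad \Delta_qu=f_-\ \text{ in }\Omega_-,\qquad |f_\pm|\le F.$$

Then u is Lipschitz in $B_{1/2}$, with a constant depending only on $n,p,q,F,G_0,G_1$ and $\|u\|_\infty$.

This covers every law $u_\nu^+=G(u_\nu^-,x,\nu)$ with $G_0\le G\le G_1$. No continuity, monotonicity or growth rate of G is needed, so the theorem is new also for p=q≠2.

For the last result fix s∈(0,1) and write $X=(x,t)\in\mathbb R^n\times\mathbb R$. Let $\mathcal H=H^1(S^n_+;t^{1-2s})$ be the weighted Sobolev space on the upper hemisphere, and put

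$$\mathcal R(g)=\frac{\int_{S^n_+}t^{1-2s}|\nabla_{S^n}g|^2}{\int_{S^n_+}t^{1-2s}g^2}.$$

Let $\gamma_s(\lambda)$ be the nonnegative root of γ(γ+n−2s)=λ. For an open set $E\subset S^{n-1}$, let λ(E) be the infimum of $\mathcal R$ over functions whose trace vanishes outside E. By definition,

$$\nu_s^{ACF}=\tfrac12\inf_{E_1\cap E_2=\emptyset}\big[\gamma_s(\lambda(E_1))+\gamma_s(\lambda(E_2))\big].$$

**Theorem D (fractional Friedland–Hayman inequality).** If $g_1,g_2\in\mathcal H\setminus\{0\}$ and their traces satisfy $g_1g_2=0$ a.e. on $S^{n-1}$, then

$$\gamma_s(\mathcal R(g_1))+\gamma_s(\mathcal R(g_2))\ge 2s .$$

Consequently $\nu_s^{ACF}=s$ for all n≥2 and s∈(0,1).

Equality holds for two complementary hemispheres and for the pair $(\emptyset,S^{n-1})$ [TVZ2]. We do not classify the equality cases.

The monotonicity formula of [TVZ2, §2.2] is the statement below with $r^{-4\nu_s^{ACF}}$ in place of $r^{-4s}$. Theorem D therefore gives its sharp form.

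**Corollary E.** Let $v_1,v_2\in H^1(B_R^+;t^{1-2s})$ be continuous, with $v_i(0)=0$ and $v_1v_2=0$ on {t=0}. Suppose $\int_{B_R^+} t^{1-2s}\nabla v_i\cdot\nabla(v_i\phi)\le0$ for all $0\le\phi\in C_c^\infty(B_R)$. Then

$$r\mapsto \frac1{r^{4s}}\prod_{i=1}^2\int_{B_r^+}\frac{t^{1-2s}|\nabla v_i|^2}{|X|^{n-2s}}\,dX$$

is nondecreasing on (0,R).

### 1.3 Method and credit

The question of a product bound for the p-Laplacian comes from Dipierro and Karakhanyan [DK1], who treated the p-Bernoulli problem for n=2 and p close to 2. As in their work, exact monotonicity is not needed. It is enough to bound a *product* of the two phases, and in a product each phase can be *normalized separately*. A balance between the phases then gives linear growth.

Our Lipschitz proofs have a similar outline, but we evaluate the two phases at two different points. The product can then be bounded by the maximum principle, with no perturbation from p=2.

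The doubling of variables follows Ishii and Lions [IL]. The test directions are a weighted form of reflection coupling [LR]. Two-point maximum principles for logarithms of solutions appear, for example, in [AC]. The use of tangent balls to pass from a product bound to a Lipschitz bound goes back to Caffarelli [C].

We use the standard theory of $\Delta_pw=f$ with |f|≤F: the comparison principle, and the Harnack and gradient estimates [S, T]

$$\sup_{B_{r/2}}w\le C\big(\inf_{B_{r/2}}w+r(Fr)^{\frac1{p-1}}\big)\ \ (w\ge0\text{ in }B_r),\qquad |\nabla w(0)|\le C\big(r^{-1}\sup_{B_r}|w|+(Fr)^{\frac1{p-1}}\big).$$

By comparison, if w is continuous and $\Delta_pw\ge-F$ weakly, then $\Delta_p\phi\ge-F$ at every point where a C² function φ with ∇φ≠0 touches w from above.

## 2. The two-point estimate

Put

$$\varepsilon=\min\Big\{\frac{\theta}{2(p-1)},\frac{1-\theta}{2(q-1)}\Big\}.$$

**Proposition 2.1.** Let 0<γ≤1, F≥0 and K≥1. Let $u,v\in C(\overline B_1)$ satisfy 0≤u,v≤1, uv=0, and

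$$\Delta_pu\ge-F\ \text{ in }B_1\cap\{u>0\},\qquad \Delta_qv\ge-F\ \text{ in }B_1\cap\{v>0\}.$$

If F>0, assume also that whenever u(x)v(y)>0,

$$\max\Big\{\Big(\frac{u(x)}{|x-y|}\Big)^{\theta},\Big(\frac{v(y)}{|x-y|}\Big)^{1-\theta}\Big\}\le K|x-y|^{\gamma-1-\varepsilon}. \tag{2.1}$$

Then, for $x,y\in B_1$,

$$u(x)^\theta v(y)^{1-\theta}\le C(n,p,q,\gamma,F,K)\,\frac{|x-y|^\gamma}{(1-|x|^2)^2}.$$

Theorem A follows by taking F=0 and γ=K=1, after dividing u and v by their respective suprema. To obtain (1.1), replace (x,y) by (rx,ry) and let r→0.

*Proof.* In this proof C depends only on n,p,q,γ. Define

$$\omega(d)=\int_0^d\tau^{\gamma-1}e^{-\sqrt\tau}\,d\tau,\qquad \Psi(x)=(1-|x|^2)^{-2}.$$

For 0<d≤2 we have

$$\frac d{10}\le\frac{d^\gamma}5\le d\,\omega'(d)\le\omega(d)\le\frac{d^\gamma}\gamma,\qquad \frac{\omega''(d)}{\omega'(d)}\le-\frac1{2\sqrt d}. \tag{2.2}$$

Let $W(x,y)=u(x)^\theta v(y)^{1-\theta}$. It suffices to reach a contradiction, for L large, from the assumption

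$$M:=\sup_{B_1\times\overline B_1}\big[W(x,y)-L\Psi(x)\omega(|x-y|)\big]>0 .$$

Set $\Phi(x,y)=M+L\Psi(x)\omega(|x-y|)$, so that W≤Φ.

**Step 1: the contact point.** The function W is uniformly continuous, is at most 1, and vanishes on the diagonal. On the set where the bracket is at least M/2, the distance |x−y| is therefore bounded below, and hence Ψ(x) is bounded above. So the supremum is attained.

From now on (x,y) is a maximum point. There W=Φ, u(x)>0, v(y)>0 and d:=|x−y|>0. Since LΨω≤1, (2.2) gives

$$d\le 10(1-|x|^2)^2/L .$$

For L>20 this implies d<1−|x|. In particular d<1 and $y\in B_1$. It also gives

$$\frac{|\nabla\Psi|}\Psi\le\frac C{\sqrt{Ld}},\qquad \frac{|D^2\Psi|}\Psi\le\frac C{Ld}. \tag{2.3}$$

Put e=(x−y)/d and A=LΨ(x)ω′(d). Then

$$\nabla_y\Phi=-Ae,\qquad\nabla_x\Phi=A(e+h),\qquad h=\frac{\omega}{\omega'}\frac{\nabla\Psi}{\Psi}.$$

By (2.2) and (2.3),

$$|h|^2\le Cd/L,\qquad \Phi\ge Ad,\qquad A\ge Ld^{\gamma-1}/5. \tag{2.4}$$

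Take L so large that |h|≤1/2. Write $\nabla_x\Phi=P\nu$ with P>0 and |ν|=1. Then

$$|P-A|\le A|h|,\qquad|\nu-e|\le2|h|,\qquad\nu\cdot e>0.$$

**Step 2: the test directions.** Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $e^\perp$. Let R be a rotation with Re=ν and ‖R−I‖=|ν−e|. In $\mathbb R^n\times\mathbb R^n$ set

$$Z_i=(Re_i,e_i)\quad(i<n),\qquad Z_n=(a\nu,-be),$$

and let $\Sigma=\sum_{i=1}^nD^2\Phi(Z_i,Z_i)$.

For Z=(ξ,ζ), write ξ−ζ=ke+w with w⊥e. Direct differentiation gives

$$\frac{D^2\Phi(Z,Z)}A=\frac{\omega''}{\omega'}k^2+\frac{|w|^2}d+2k\frac{\nabla\Psi\cdot\xi}\Psi+\frac\omega{\omega'}\frac{D^2\Psi(\xi,\xi)}\Psi .$$

Every $Z_i$ has |w|≤C|h| and |k|≤C, and $Z_n$ has k≥b. By (2.2)–(2.4), for L large,

$$\frac\Sigma A\le-\frac{b^2}{2\sqrt d}+\frac C{\sqrt{Ld}}+\frac CL\le-\frac{b^2}{4\sqrt d}. \tag{2.5}$$

**Step 3: the equations.** The function θ log u+(1−θ) log v−log Φ has a local maximum at (x,y). Let H=D² log Φ(x,y) and ι>0. The theorem on sums [CIL, Theorem 3.2] gives symmetric matrices $X_1,X_2$ such that:

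- $(P\nu/\Phi,X_1)$ lies in the closed superjet of θ log u at x;
- $(-Ae/\Phi,X_2)$ lies in the closed superjet of (1−θ) log v at y;
- $\operatorname{diag}(X_1,X_2)\le H+\iota H^2$.

Define

$$T_1=\sum_{i<n}X_1(Re_i,Re_i)+a^2X_1(\nu,\nu),\qquad T_2=\sum_{i<n}X_2(e_i,e_i)+b^2X_2(e,e).$$

We have $\nabla\Phi\cdot Z_i=0$ for i<n, and $\nabla\Phi\cdot Z_n=aP+bA$. Testing the matrix inequality on the $Z_i$ and summing gives

$$T_1+T_2\le\frac\Sigma\Phi-\frac{(aP+bA)^2}{\Phi^2}+O(\iota). \tag{2.6}$$

Put

$$\kappa_1=\frac{u(x)P}{\theta\Phi},\qquad \kappa_2=\frac{v(y)A}{(1-\theta)\Phi}.$$

The corresponding element of the closed superjet of u has gradient $\kappa_1\nu\neq0$ and Hessian

$$\frac{u(x)}\theta\Big(X_1+\frac{P^2}{\theta\Phi^2}\nu\otimes\nu\Big).$$

Since a²=p−1, the inequality $\Delta_pu\ge-F$ gives the first bound below. The second follows in the same way from $\Delta_qv\ge-F$:

$$T_1\ge-\frac{a^2P^2}{\theta\Phi^2}-\frac{FP}\Phi\kappa_1^{1-p},\qquad T_2\ge-\frac{b^2A^2}{(1-\theta)\Phi^2}-\frac{FA}\Phi\kappa_2^{1-q}.$$

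The choice θ=a/(a+b) produces the key cancellation

$$\frac{a^2P^2}\theta+\frac{b^2A^2}{1-\theta}-(aP+bA)^2=ab\,(P-A)^2 .$$

Insert the lower bounds into (2.6) and let ι→0. This yields

$$\Sigma\ge-\frac{ab(P-A)^2}\Phi-2FA\big(\kappa_1^{1-p}+\kappa_2^{1-q}\big).$$

By (2.4), (P−A)²/Φ≤A|h|²/d≤CA/L. Comparing with (2.5), we obtain

$$\frac{b^2}{4\sqrt d}\le\frac CL+2F\big(\kappa_1^{1-p}+\kappa_2^{1-q}\big). \tag{2.7}$$

If F=0, this is false for large L, because d<1.

**Step 4: the case F>0.** We use P≥A/2, the identity $\Phi=u(x)^\theta v(y)^{1-\theta}$, (2.4) and (2.1), in that order:

$$\kappa_1^\theta\ge\frac12\Big(\frac{u(x)A}\Phi\Big)^\theta=\frac{A^\theta}2\Big(\frac\Phi{v(y)}\Big)^{1-\theta}\ge\frac A2\Big(\frac d{v(y)}\Big)^{1-\theta}\ge\frac{Ld^\varepsilon}{10K}.$$

Likewise $\kappa_2^{1-\theta}\ge A(d/u(x))^\theta\ge Ld^\varepsilon/(10K)$. By the definition of ε and since d<1,

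$$\kappa_1^{1-p}+\kappa_2^{1-q}\le\Big[(10K/L)^{\frac{p-1}\theta}+(10K/L)^{\frac{q-1}{1-\theta}}\Big]d^{-1/2}.$$

This contradicts (2.7) when L is large in terms of n,p,q,γ,F,K. ∎

## 3. Viscosity solutions: proof of Theorem C

We first show that a steep phase forces a definite amount of the other phase nearby.

**Lemma 3.1.** In the setting of Theorem C there is $N_0=N_0(n,p,q,F,G_0,G_1)$ with the following property. Suppose $\delta=\operatorname{dist}(x_0,\Gamma)>0$, $\overline B_{2\delta}(x_0)\subset B_1$ and $|u(x_0)|\ge N_0\delta$. Then there is $y\in\overline B_{2\delta}(x_0)$ with $u(y)u(x_0)<0$ and |u(y)|≥δ.

*Proof.* Let $\psi(x)=e^{-\mu|x|^2}-e^{-\mu}$. Then

$$\Delta_p\psi=|\nabla\psi|^{p-2}e^{-\mu|x|^2}\big(4\mu^2(p-1)|x|^2-2\mu(n+p-2)\big).$$

Fix μ so large that $\Delta_p\psi$ and $\Delta_q\psi$ are both at least some $c_0>0$ on {1/2≤|x|≤2}. Put

$$\psi_\delta(x)=\delta\,\psi\big((x-x_0)/\delta\big),\qquad\varphi(x)=\delta-|x-x_0| .$$

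On $\{\delta/2\le|x-x_0|\le2\delta\}$ these two functions have the same sign and comparable size. Choose $z\in\Gamma\cap\partial B_\delta(x_0)$.

Suppose first that $u(x_0)=N\delta$ with N large, and that u≥−δ on $\overline B_{2\delta}(x_0)$. We have $B_\delta(x_0)\subset\Omega_+$, and Harnack's inequality gives u≥cNδ on $B_{\delta/2}(x_0)$. Also $\Delta_p(cN\psi_\delta)\ge F$ in the annulus $\{\delta/2<|x-x_0|<\delta\}$. By comparison,

$$u\ge cN\psi_\delta\ge c'N\varphi\qquad\text{on }\{\delta/2\le|x-x_0|\le\delta\}. \tag{3.1}$$

Next fix λ=λ(n,p,q,F) with λψ≤−1 on $\partial B_2$ and $\lambda^{q-1}c_0\ge F$. Then $u\ge\lambda\psi_\delta$ on the boundary of the annulus $\{\delta<|x-x_0|<2\delta\}$. The open subset of this annulus where $u<\lambda\psi_\delta$ lies in {u<0}, where $\Delta_qu\le F$. By comparison that subset is empty.

Thus $u\ge c'N\varphi^+-\beta\varphi^-$ near z, with a fixed β=β(n,p,q,F). By (1.2), $c'N\le G_1(\beta)$. This is impossible for large N.

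Now suppose that $u(x_0)=-N\delta$ and u≤δ on $\overline B_{2\delta}(x_0)$. Then $B_\delta(x_0)\subset\Omega_-$. Apply the same barriers to −u, with p and q exchanged. They give

$$u\le\beta'(-\varphi)^+-c'N(-\varphi)^-\qquad\text{near }z,$$

with a fixed β′. By (1.2), $G_0(c'N)\le\beta'$. This is again impossible for large N. ∎

*Proof of Theorem C.* Let δ(x)=min{1,dist(x,Γ)}. Define

$$\gamma_0=\min\{\theta,1-\theta\},\qquad\gamma_{k+1}=\min\{1,\gamma_k+\varepsilon\}.$$

We prove by induction on k that for every ρ<1,

$$u^+(x)^\theta\le C\,\delta(x)^{(\gamma_k-1+\theta)^+},\qquad u^-(x)^{1-\theta}\le C\,\delta(x)^{(\gamma_k-\theta)^+}\qquad(x\in\overline B_\rho). \tag{3.2}$$

Here C depends on k, ρ and the data. For k=0 both exponents vanish, so (3.2) holds.

Assume (3.2) for k. If $x,y\in\overline B_\rho$ and u(x)>0>u(y), then the segment [x,y] meets Γ. Hence δ(x),δ(y)≤d:=|x−y|≤2, and

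$$\max\big\{(u^+(x)/d)^\theta,\ (u^-(y)/d)^{1-\theta}\big\}\le Cd^{\gamma_k-1}\le Cd^{\gamma_{k+1}-1-\varepsilon}.$$

So Proposition 2.1 applies to the functions $u^\pm(\rho\,\cdot)/(1+\|u\|_\infty)$, with $\gamma=\gamma_{k+1}$. Since ρ<1 is arbitrary, on every compact subset of $B_1$ we get

$$u^+(x)^\theta u^-(y)^{1-\theta}\le C|x-y|^{\gamma_{k+1}}. \tag{3.3}$$

Now let $x\in\overline B_\rho$ with u(x)>0 and δ=δ(x)<(1−ρ)/4. Either $u(x)\le N_0\delta$, or Lemma 3.1 gives y with |x−y|≤2δ and u⁻(y)≥δ. In the second case we apply (3.3). In both cases

$$u^+(x)^\theta\le C\delta^{\gamma_{k+1}-1+\theta}.$$

If this exponent is negative, or if δ(x)≥(1−ρ)/4, we use the boundedness of u instead. The argument for u⁻ is symmetric. This proves (3.2) for k+1.

After finitely many steps $\gamma_k=1$, and so |u|≤Cδ in $B_{3/4}$. For $x\in B_{1/2}\setminus\Gamma$, the gradient estimate in the ball about x of radius min{δ(x),1/4} gives |∇u(x)|≤C. Since u is continuous and vanishes on Γ, it is Lipschitz in $B_{1/2}$. ∎

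## 4. Minimizers: proof of Theorem B

For p=q, minimizers are p-harmonic, so we assume p≠q. We use three facts about a local minimizer u from [CKS, Theorem 1.1 and §3].

1. u is locally Hölder continuous. Interior Hölder seminorms of u⁺ and u⁻ are bounded by constant multiples of $\|u^+\|_{L^p}$ and $\|u^-\|_{L^q}$ respectively, with an exponent depending only on n,p,q.
2. u⁺ is a weak p-subsolution and u⁻ is a weak q-subsolution.
3. For λ,r>0, the function $r^{-1}\big(\lambda^{1/p}u^+-\lambda^{1/q}u^-\big)(z+r\,\cdot)$ is again a local minimizer.

By continuity, u is p-harmonic in {u>0} and q-harmonic in {u<0}.

**Lemma 4.1.** There is $c_1=c_1(n,p,q)>0$ with the following property. If w is a local minimizer near $\overline B_4$ and

$$w(0)=0,\qquad\sup_{B_4}w^+=1,\qquad\sup_{B_{1/2}}w^+\ge\tfrac1{16},$$

then $\sup_{B_4}w^-\ge c_1$.

*Proof.* Otherwise there are such minimizers $w_k$ with $\sup_{B_4}w_k^-\to0$. By fact 1, a subsequence of $w_k^+$ converges uniformly on $\overline B_2$ to a continuous $w_\infty\ge0$. This limit satisfies $w_\infty(0)=0$ and $\sup_{B_{1/2}}w_\infty\ge1/16$. By fact 2 and Caccioppoli's inequality,

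$$\|\nabla w_k^+\|_{L^p(B_2)}\le C,\qquad\|w_k^-\|_{W^{1,q}(B_2)}\to0.$$

Let $h_k\ge0$ be the p-harmonic function in $B_1$ with boundary values $w_k^+$. Fix $\zeta\in C_c^\infty(B_2)$ with 0≤ζ≤1 and ζ=1 on $B_1$. As in [CKS, §3], compare $w_k$ with the function equal to $h_k$ in $B_1$ and to $w_k^+-(1-\zeta)w_k^-$ outside $B_1$. Minimality gives

$$\int_{B_1}|\nabla w_k^+|^p\le\int_{B_1}|\nabla h_k|^p+o(1).$$

On the other hand, $h_k$ minimizes the p-energy, so in $L^p(B_1)$

$$\|\nabla h_k\|\le\|\tfrac12\nabla(h_k+w_k^+)\|\le\|\nabla w_k^+\|.$$

Uniform convexity yields $\|\nabla(w_k^+-h_k)\|\to0$. By Poincaré's inequality, $h_k\to w_\infty$ in $L^p(B_1)$, and a.e. along a subsequence.

Harnack's inequality $h_k(x)\le Ch_k(y)$ for $x,y\in B_{1/2}$ therefore passes to the continuous limit. This gives $1/16\le Cw_\infty(0)=0$, a contradiction. ∎

*Proof of Theorem B.* By fact 3 we may assume that the ball is $B_1$ and that the bracket on the right-hand side equals 1. Then |u|≤1 in $B_1$. By symmetry between the phases, it suffices to bound $|\nabla u(x_0)|$ at points $x_0\in B_{1/4}$ with $u(x_0)>0$.

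Let $\delta=\operatorname{dist}(x_0,\{u\le0\})$. If δ≥1/8, the gradient estimate gives the bound. Otherwise let z be a nearest zero of u, and put $N=u(x_0)/\delta$. The Harnack and gradient estimates give $|\nabla u(x_0)|\le CN$, so we must bound N.

For 0<r≤δ/2 define $m_\pm(r)=r^{-1}\sup_{B_r(z)}u^\pm$. Since $B_r(z)\subset B_{1/2}$, Theorem A gives

$$m_+(r)^\theta m_-(r)^{1-\theta}\le C. \tag{4.1}$$

The proof of (3.1) uses only the equation in $B_\delta(x_0)$, and for F=0 it works for every N>0. Hence

$$m_+(r)\ge c'N\qquad(0<r\le\delta/2). \tag{4.2}$$

It follows that some r∈(0,δ/2] satisfies $m_+(r/8)\ge m_+(r)/2$. Otherwise $m_+(8^{-k}\delta/2)\to0$, contrary to (4.2).

For this r, normalize the two phases separately:

$$w(x)=\frac4r\left[\frac{u^+(z+rx/4)}{4m_+(r)}-\frac{u^-(z+rx/4)}{(4m_+(r))^{p/q}}\right].$$

By fact 3 and the choice of r, w satisfies the hypotheses of Lemma 4.1. Therefore $m_-(r)\ge c\,m_+(r)^{p/q}$. Now (4.1) gives $m_+(r)\le C$, and (4.2) gives N≤C. ∎

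## 5. The fractional inequality: proof of Theorem D

Let

$$\mathcal L=\Delta_x+\partial_t^2+\frac{1-2s}t\partial_t .$$

On C² functions that are even in t, this operator extends continuously to {t=0} as $\Delta_x+(2-2s)\partial_t^2$.

**Step 1: reduction to separated smooth sets.** We use the following standard properties of $\mathcal H$. Functions smooth up to the boundary are dense. The lattice operations are continuous and commute with the trace. The kernel of the trace is the closure of $C_c^\infty(S_+^n)$. The embedding into weighted L² is compact.

Replacing $g_i$ by $|g_i|$, assume $g_i\ge0$. Put $w=g_1-g_2$ and $m=\min\{g_1,g_2\}$. Then m has zero trace, $g_1=w^++m$ and $g_2=w^-+m$. Choose smooth $w_k\to w$, and $m_k\in C_c^\infty(S^n_+)$ with $m_k\to m$. The functions

$$(w_k-1/k)^++m_k,\qquad(-w_k-1/k)^++m_k$$

converge in $\mathcal H$ to $g_1$ and $g_2$, and their traces have disjoint compact supports. So it suffices to treat pairs with this property.

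If one trace is zero, the inequality holds because $\gamma_s(\lambda(\emptyset))=2s$; the positive eigenfunction is $t^{2s}$. Otherwise, enclose the two supports in smooth open sets $E_1,E_2\subset S^{n-1}$ with disjoint closures. The numbers

$$\alpha=\gamma_s(\lambda(E_1)),\qquad\beta=\gamma_s(\lambda(E_2))$$

are positive, and it remains to prove α+β≥2s.

Extend the nonnegative first eigenfunctions homogeneously, with degrees α and β, and evenly in t. Call the extensions U and V. Let $K_i\subset\{t=0\}$ be the closed cone over $S^{n-1}\setminus E_i$. Then U is a weak solution of $\operatorname{div}(|t|^{1-2s}\nabla U)=0$ off $K_1$. It has the following properties, and so does V with respect to $K_2$.

- U is continuous on $\mathbb R^{n+1}$, vanishes on $K_1$, and is positive elsewhere. This follows from the Harnack inequality [FKS] and the Wiener criterion [FJK]. The criterion applies because, at each of its points and at all small scales, $K_1$ contains an n-dimensional disc of comparable size. Continuity at 0 follows from homogeneity.
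- U is smooth off $K_1$, also across {t=0}, because even solutions are smooth [STV]. There $\mathcal LU=0$.
- $U\le C|t|^{2s}$ near each point of the relative interior of $K_1$. To see this, compare U in a small half-cylinder about $(x_0,0)$ with a multiple of the $\mathcal L$-harmonic function $|x-x_0|^2-\frac n{2-2s}t^2+C't^{2s}$, with C′ large, and evaluate at $x=x_0$.

**Step 2: a two-point maximum.** For X=(x,t) and Y=(y,t′), let Y*=(y,−t′) and

$$D(X,Y)=\tfrac12\big(|X-Y|+|X-Y^*|\big).$$

The function D is 1-homogeneous and even in each of t and t′. It satisfies D≥max{|t|,|t′|}, and it vanishes only when X=Y∈{t=0}.

Suppose for contradiction that σ:=(α+β)/2<s. The quotient

$$Q(X,Y)=\frac{U(X)V(Y)}{D(X,Y)^{2\sigma}}$$

is 0-homogeneous. Every nonzero $X_0\in\{t=0\}$ lies in the relative interior of $K_1$ or of $K_2$. Hence $Q\le CD^{2s-2\sigma}$ near $(X_0,X_0)$.

So Q extends continuously to the sphere |X|²+|Y|²=1, with value zero where D=0. It therefore has a positive global maximum, at a pair (X,Y) with D>0 and, by evenness, t,t′≥0.

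The functions f=log U and g=log V are smooth near X and Y respectively, and

$$\mathcal Lf=-|\nabla f|^2,\qquad\mathcal Lg=-|\nabla g|^2. \tag{5.1}$$

**Step 3: the maximum is not on the diagonal.** Suppose X=Y. Then t>0, and D=t along the diagonal. So f+g−2σ log t has a local maximum at X. Thus, for some vector ζ,

$$\nabla f=\frac\sigma te_t+\zeta,\qquad\nabla g=\frac\sigma te_t-\zeta,\qquad\mathcal L(f+g)\le2\sigma\mathcal L\log t=-\frac{4\sigma s}{t^2}.$$

Now move only the first point. Since

$$D(X+\xi,X)=t+\tfrac12(|\xi|+\xi\cdot e_t)+O(|\xi|^2),$$

maximality gives $\nabla f\cdot\xi\le\frac\sigma t(|\xi|+\xi\cdot e_t)$ for all ξ. That is, |ζ|≤σ/t. By (5.1),

$$\mathcal L(f+g)=-\frac{2\sigma^2}{t^2}-2|\zeta|^2\ge-\frac{4\sigma^2}{t^2}.$$

Hence σ≥s, a contradiction.

**Step 4: the maximum is not off the diagonal.** Suppose X≠Y. Since t,t′≥0, also X≠Y*, so D is smooth near (X,Y).

We will construct positive smooth functions $P_1$ near X and $P_2$ near Y. Each is even in t if its base point lies on {t=0}. Writing $\phi=f-\sigma\log P_1$ and $\chi=g-\sigma\log P_2$, they satisfy:

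(i) $\mathcal LP_1^s=\mathcal LP_2^s=0$, and $\nabla P_1(X)\ne0$;

(ii) ∇φ(X)=0 and ∇χ(Y)=0;

(iii) $\mathcal L\phi(X)+\mathcal L\chi(Y)\le0$.

These three properties are contradictory. By (i), $\mathcal L\log P_i=-s|\nabla\log P_i|^2$. Together with (5.1) and (ii), this gives

$$\mathcal L\phi(X)+\mathcal L\chi(Y)=\sigma(s-\sigma)\big(|\nabla\log P_1(X)|^2+|\nabla\log P_2(Y)|^2\big)>0,$$

contrary to (iii). It remains to construct $P_1$ and $P_2$.

*Case x=y.* Exchanging U and V if necessary, assume t>t′≥0. Take $P_1(z,\tau)=\tau^2$ and $P_2=1$. Then (i) holds.

For τ>|τ′| we have D((z,τ),(z,τ′))=τ, and the horizontal derivatives of D vanish at such pairs. The first-order conditions at the maximum therefore give (ii).

Moreover, φ(z,τ)+χ(z,τ′) has a local maximum at (x,t,t′). Hence

$$\Delta_x\phi(X)+\Delta_x\chi(Y)\le0,\qquad\phi_{tt}(X)\le0,\qquad\chi_{tt}(Y)\le0.$$

At a critical point, $\mathcal L$ acts as $\Delta_x+k\,\partial_t^2$, where k=1 off {t=0} and k=2−2s>0 on it. This proves (iii).

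*Case x≠y.* Put e=(x−y)/|x−y|. There is a point o on the line through x and y such that X and Y are at the same distance r>0 from (o,0). Use cylindrical coordinates

$$(\rho,\vartheta,z)\mapsto(o+\rho\cos\vartheta\,e+z,\ \rho\sin\vartheta),\qquad z\in e^\perp\subset\mathbb R^n .$$

Then $X=(r,\vartheta_1,0)$ and $Y=(r,\vartheta_2,0)$, with $0\le\vartheta_1<\vartheta_2\le\pi$. Take

$$P_1=\rho(1+\cos\vartheta),\qquad P_2=\rho(1-\cos\vartheta).$$

These are positive at X and Y respectively. We have $\mathcal LP_i=(2-2s)/\rho$ and $|\nabla P_i|^2=2P_i/\rho$, which gives (i).

Let X′=(ρ,ϑ,z) and Y′=(ρ′,ϑ′,z′) be near X and Y. The squares of the two distances in D are

$$\rho^2+\rho'^2-2\rho\rho'\cos(\vartheta'\mp\vartheta)+|z-z'|^2 .$$

On the submanifold {ρ=ρ′, z=z′} it follows that

$$D=\rho\Big(\sin\frac{\vartheta'-\vartheta}2+\sin\frac{\vartheta'+\vartheta}2\Big)=2\rho\cos\frac\vartheta2\,\sin\frac{\vartheta'}2 .$$

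Thus on this submanifold

$$D(X',Y')^2=P_1(X')P_2(Y'). \tag{5.2}$$

Both sides of (5.2) are invariant under the exchange ρ↔ρ′ and under the exchange z↔z′. They therefore agree to first order in all variables at (X,Y). The first-order conditions at the maximum give (ii).

By (5.2), the function φ(ρ,ϑ,z)+χ(ρ,ϑ′,z) has a local maximum at $(r,\vartheta_1,\vartheta_2,0)$. Hence

$$(\partial_\rho^2+\Delta_z)\phi(X)+(\partial_\rho^2+\Delta_z)\chi(Y)\le0,\qquad\phi_{\vartheta\vartheta}(X)\le0,\qquad\chi_{\vartheta\vartheta}(Y)\le0 .$$

At a critical point with ρ=r, the operator $\mathcal L$ acts as $\partial_\rho^2+\Delta_z+k\,r^{-2}\partial_\vartheta^2$. Here k=1 off {t=0}. On {t=0} the angular direction is vertical, and k=2−2s>0. This proves (iii).

Every case leads to a contradiction. Hence α+β≥2s, which proves the inequality and gives $\nu_s^{ACF}\ge s$. The pair $(\emptyset,S^{n-1})$ has exponents 2s and 0, so $\nu_s^{ACF}=s$. ∎
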